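\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\PGL}{PGL}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{mydef}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\title{Every Elliptic Curve Lies on Every K3 Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

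\section*{Summary}
Let $X$ be a projective K3 surface over an algebraically closed field of characteristic zero. We prove that \emph{every} elliptic curve $E$ is the normalisation of infinitely many curves on $X$. No genericity assumption is made on $X$ or on $E$. The same holds for Enriques surfaces.

The curves are lifted from characteristic $p$. We attach two rational curves to an inseparable map from $E$, and show that the resulting stable map has a lift in which a node is smoothed, although neither $X$ nor $E$ is allowed to vary.

\section{Introduction}
A projective K3 surface is swept out by curves of geometric genus one. This theorem of Bogomolov and Mumford, \cite{MM}, is one of the main tools in the study of zero-cycles and entire curves on such surfaces. It says nothing, however, about \emph{which} elliptic curves occur.

Questions of this kind are hardest when the surface is arbitrary rather than general. Curves are usually produced by deforming a stable map from a special surface to a general one, and on specialising to a given surface they may break up or become multiple covers. For rational curves this difficulty was overcome by Bogomolov--Hassett--Tschinkel, Li--Liedtke and Chen--Gounelas--Liedtke, \cite{BHT}, \cite{LL}, \cite{CGL}. In this paper we overcome it for curves of genus one whose modulus is also prescribed.

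\subsection{Elliptic curves with prescribed modulus}
Let $k$ be an algebraically closed field of characteristic zero. We say that a smooth curve \emph{lies on} a surface $X$ if it is the normalisation of an integral curve in $X$.

\begin{question}\label{quest}
Given a projective K3 surface $X$ over $k$, which elliptic curves lie on $X$, and which do so in infinitely many ways?
\end{question}

To our knowledge, the best result in this direction is the second part of the following theorem. Both parts will be used in our proof.

\begin{thm}[{\cite[Thm.\ A]{CGL}, \cite[Thm.\ A]{CG}}]\label{known}
Let $X$ be a projective K3 surface over $k$.
\begin{enumerate}
\item $X$ contains infinitely many rational curves.
\item There is a non-isotrivial, smooth, proper family $\EE\to U$ of genus one curves over an irreducible curve, and a morphism $\EE\to X$ which maps some fibre birationally onto its image.
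\end{enumerate}
\end{thm}

Thus all but finitely many elliptic curves lie on $X$. The exceptions are not controlled, and a given family can miss any $j\neq 0,1728$. For example, if $c\neq 0,-4/27$, then
$$(t^2-c)y^2=x^3+x+t$$
is a non-isotrivial elliptic K3 surface with no smooth fibre of invariant $6912/(4+27c)$. Chen and Gounelas construct infinitely many families, so the curves outside a countable set lie on $X$ in infinitely many ways. This gives no information about a prescribed curve $E$, and over $\overline{\mathbb{Q}}$ it is vacuous. Nor does it help to pass to an isogenous curve, since the resulting map from $E$ is not birational onto its image.

Our main result answers Question \ref{quest} in full.

\begin{thm}\label{main}
Let $X$ be a projective K3 surface over $k$, let $H$ be an ample line bundle on $X$, and let $E$ be any elliptic curve over $k$. Then there are morphisms $f:E\to X$, birational onto their image, with $\deg f^*H$ arbitrarily large. In particular, the curves on $X$ with normalisation $E$ are Zariski dense.
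\end{thm}

The construction also applies to Enriques surfaces, which settles the question for all surfaces of Kodaira dimension zero.

\begin{cor}\label{enriques}
Let $Y$ be a smooth projective surface over $k$ of Kodaira dimension zero. If $Y$ is birational to a K3 or Enriques surface, then every elliptic curve is the normalisation of infinitely many curves on $Y$. Otherwise the elliptic curves lying on $Y$ belong to at most two isogeny classes.
\end{cor}

\subsection{Lifting inseparable combs}
Theorem \ref{known} provides an unramified map $g:E\to X$, which in general factors through an isogeny. One would like to make it birational by attaching rational curves and smoothing the nodes. In characteristic zero, a rational curve attached transversally can never be smoothed inside the fixed surface $X$, see Corollary \ref{transverse}. In \cite{BHT}, \cite{LL} and in the regeneration theorem of \cite{CGL}, nodes are forced to smooth by passing to a specialisation of $X$ with larger Picard group and using curves whose classes do not lift.

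Our mechanism is different: the class of every component lifts, and no jump of the Picard number is needed. We reduce modulo a large prime and, as in Mori's work \cite{Mori}, compose $g$ with Frobenius. The differential of the map then vanishes, and with it the obstruction above. After attaching two rational curves at suitable points, we show in Section \ref{sec:insep} that the nodes can be smoothed over $\overline{\mathbb{F}}_p[t]/(t^{p+1})$, but not over $\overline{\mathbb{F}}_p[[t]]$. The second fact implies that the moduli space is flat over the Witt vectors. The first then shows that it has a point in characteristic zero at which a node has disappeared.

For the flatness we need the extra dimension which is gained by including non-algebraic deformations of the K3 surface. This idea is due to Bryan--Leung, \cite{BL}; see \cite[\S 2.2]{Kem} for a treatment over $\mathbb{C}$ and \cite{BHT}, \cite{CGL} for mixed characteristic.

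\section{Deformations of combs}\label{sec:combs}
This section collects the deformation theory that we need. We first describe a family of stable maps near a rational tail, then derive a residue condition which the tail imposes, and finally give a criterion for flatness in mixed characteristic. Throughout, $\kappa$ is an algebraically closed field, $X$ is a K3 surface over $\kappa$ with nonzero regular two-form $\sigma$, and $E$ is an elliptic curve over $\kappa$.

\subsection{Local structure near a tooth}
Let $v$ be the standard coordinate on $\PP^1$.

\begin{mydef}
A \emph{comb} consists of a non-constant morphism $f_0:E\to X$ (the \emph{handle}), two distinct points $q_1,q_2\in E$, and two morphisms $\nu_i:\PP^1\to X$ (the \emph{teeth}), unramified at $0$, with $\nu_i(0)=f_0(q_i)$. Formal coordinates $(x,y)$ on $X$ at $\nu_i(0)$ are \emph{adapted} if $\nu_i^*x=v$ and $\nu_i^*y=0$. The comb is \emph{transverse} at $q_i$ if $f_0^*y$ vanishes to order one at $q_i$.
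\end{mydef}

Glueing the teeth to $E$ gives a nodal curve $D$ of arithmetic genus one, and a stable map
$$(h,f):D\to E\times X,$$
where $h$ contracts the teeth. This stable map has no automorphisms. By a \emph{deformation of the comb} we mean a deformation $(h,f):\DD\to E\times X$ of it. The factor $E$ serves to keep the modulus of the handle fixed.

\begin{lem}\label{normal}
Consider a deformation of a comb over a local Artin $\kappa$-algebra $A$ with residue field $\kappa$, and let $z$ be a local parameter of $E$ at $q_i$. Then $h$ is an isomorphism over $E\setminus\{q_1,q_2\}$. There are $\delta,\eps\in\mm_A$ such that, with $u=z-\delta$,
$$\DD\times_{E_A}\Spec A[[z]]\simeq\{uv_1=\eps v_0\}\subseteq\PP^1_{A[[z]]},$$
where $v_1/v_0$ restricts to the coordinate $v$ on the tooth.
\end{lem}
\begin{proof}
The first claim follows from flatness. Over $\kappa$, the scheme in question is $\{zv_1=0\}$. On it $H^2(\OO)=H^1(\OO(1))=0$, so $\OO(1)$ and its sections $v_0,v_1$ lift over $A$. They embed the deformation as a divisor $\{\alpha v_1=\beta v_0\}$, where $\alpha,\beta\in A[[z]]$ reduce to $z$ and $0$. By Weierstrass preparation we may assume $\alpha=z-\delta$. Write $\beta=\eps+\gamma\cdot(z-\delta)$ with $\eps\in A$, and replace $v_1$ by $v_1-\gamma v_0$.
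\end{proof}

We write $\eps_i$ for the element $\eps$ attached to $q_i$. It generates the ideal of the locus where the $i$-th node persists. Put $v=v_1/v_0$. The tooth with its node removed deforms to the affine line $\Spec A[1/v]$, and the complete local ring of $\DD$ at the node is
$$B=A[[u,v]]/(uv-\eps).$$
Since $\eps$ is nilpotent, restriction to the two punctured branches gives homomorphisms $B\to A((u))$, $v\mapsto\eps/u$, and $B\to A((v))$, $u\mapsto\eps/v$.

Let $(x,y)$ be adapted coordinates. For $P\in\kappa[[x,y]]$ we define $P_n\in A$ by
$$f^*P=P_0+\sum_{n\geq1}P_nu^n+\sum_{n\geq1}P_{-n}v^n\in B.$$
Taking residues in $A((v))\,dv$, we find
\begin{equation}\label{resformula}
\Res f^*(P\,dQ)=\sum_{n\geq1}n\,\eps^n\,(P_nQ_{-n}-P_{-n}Q_n).
\end{equation}

\subsection{The residue condition}
The next lemma is a local form of Bloch's semiregularity principle, \cite{Bloch}. It is needed because we have no control over the singularities of the teeth.

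Let $m$ be a positive integer with $m!\neq0$ in $\kappa$. Write $\sigma=s(x,y)\,dy\wedge dx$. Integrating the terms of $s$ of degree less than $m$ in $y$, we obtain $\Pi\in\kappa[[x,y]]$ with
$$\Pi=y\cdot(\text{unit}),\qquad \partial\Pi/\partial y\equiv s\pmod{y^m}.$$

\begin{lem}\label{residue}
In the situation of Lemma \ref{normal}, let $I\subseteq\mm_A$ be an ideal with $\eps_i\in I$ and $I^m=0$. Assume that the tooth $\PP^1_{A/I}\to X$ equals $\nu_i\circ\alpha$ for some $\alpha\in\PGL_2(A/I)$ reducing to the identity. Then $\Res f^*(\Pi\,dx)=0$.
\end{lem}
\begin{proof}
Lift $\alpha$ to $A$. The two morphisms $g_0=\nu_i\circ\alpha$ and $g_1=f$ from $\Spec A[1/v]$ to $X$ agree modulo $I$. We join them by a homotopy. Consider the local Artin ring
$$\widetilde A=\bigoplus_{n\geq0}I^n\lambda^n\subseteq A[\lambda].$$
Evaluation at $\lambda=0$ and $\lambda=1$ gives a surjection $\widetilde A\to A\times_{A/I}A$ with nilpotent kernel. As $X$ is smooth, the pair $(g_0,g_1)$ lifts to a morphism $\Gamma:\Spec\widetilde A[1/v]\to X$. We also regard $\Gamma$ as a morphism from $\Spec A[\lambda,1/v]$. Then
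$$\Gamma^*\sigma=\gamma\,d\lambda\wedge d(1/v),\qquad \gamma\in A[\lambda,1/v],$$
where differentials are taken relative to $A$.

Since $\Gamma$ agrees with $\nu_i$ modulo nilpotents, Taylor expansion at $v=0$ extends $\Gamma^*$ uniquely to a continuous homomorphism $\kappa[[x,y]]\to\widetilde A((v))$. We have $g_0^*y=0$, so the coefficients of $\Gamma^*y$ lie in $\bigoplus_{n\geq1}I^n\lambda^n$, and $(\Gamma^*y)^m=0$. Hence $\Gamma^*\sigma=d\,\Gamma^*(\Pi\,dx)$. Writing $\Gamma^*(\Pi\,dx)=a\,dv+b\,d\lambda$, this says
$$\partial_\lambda a-\partial_vb=-\gamma/v^2.$$
Neither $\partial_vb$ nor $\gamma/v^2$ has a term in $v^{-1}$, so $\partial_\lambda\Res(a\,dv)=0$. Now $\Res(a\,dv)$ lies in $\widetilde A$ and is therefore a polynomial in $\lambda$ of degree less than $m$. It must be constant. Its value at $\lambda=0$ is zero, because $g_0^*\Pi=0$, and its value at $\lambda=1$ is $\Res f^*(\Pi\,dx)$.
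\end{proof}

For unramified stable maps, the following corollary can also be read off from the normal bundle, cf.\ \cite[Lemma 2.3.4]{Kem}.

\begin{cor}\label{transverse}
Assume that $\kappa$ has characteristic zero and that the comb is transverse at $q_i$. Then $\eps_i=0$ in every deformation over a local Artin $\kappa$-algebra with residue field $\kappa$.
\end{cor}
\begin{proof}
Apply Lemma \ref{residue} with $I=\mm_A$. Modulo $\mm_A$ we have $x_{-1}=1$, $\Pi_{-1}=0$ and, by transversality, $\Pi_1\neq0$. So by (\ref{resformula}) the residue is $\eps_i$ times a unit.
\end{proof}

\subsection{Flatness in mixed characteristic}
Suppose now that $\kappa$ has characteristic $p>0$. Let $W=W(\kappa)$, and let $X_W$ and $E_W$ be projective lifts of $X$ and $E$. Given a comb, denote by $R$ the complete local ring, at the corresponding point, of the moduli space of stable maps to $E_W\times_WX_W$ over $W$, see \cite{AK}. Translations of $E$ show that $\dim R/pR\geq1$.

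\begin{prop}\label{flat}
Let $L=\OO_X(f_*D)$. Assume that $L$ extends to $X_W$, that $p\nmid(L\cdot H)$ for some line bundle $H$ on $X$, and that $\dim R/pR\leq1$. Then $R$ is flat over $W$.
\end{prop}
\begin{proof}
By \cite[\S1]{Del}, the universal deformation ring of $X$ is $S=W[[t_1,\ldots,t_{20}]]$, and the locus where $L$ extends is defined by one equation. Let $S_L$ be the corresponding quotient of $S$. As $p\nmid(L\cdot H)$, the class $c_1(L)\in H^1(\Omega_X)$ is nonzero. By Serre duality, the obstruction map $H^1(T_X)\to H^2(\OO_X)$ given by cup product with $c_1(L)$ is nonzero. Thus the equation has a nonzero linear term in the $t_j$ modulo $p$, and $S_L$ is regular of dimension $20$.

Let $\widetilde R$ be the $S$-algebra which prorepresents deformations of the stable map, where $E$ deforms as $E_W$ and $X$ deforms arbitrarily. The curve $D$ has genus one and the threefold $E\times X$ has trivial canonical bundle. So the deformation and obstruction spaces of the stable map have the same dimension $r$, and $\widetilde R$ is a quotient of $S[[s_1,\ldots,s_r]]$ by $r$ equations. In particular $\dim\widetilde R\geq21$.

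In any such deformation the line bundle $\det(f_*\OO_\DD)$ extends $L$, so $\widetilde R$ is an $S_L$-algebra. Its closed fibre is $R/pR$, whence $\dim\widetilde R\leq21$. It follows that $\widetilde R$ is a complete intersection of dimension $21$. Being Cohen--Macaulay, with closed fibre of dimension $\dim\widetilde R-\dim S_L$, it is flat over the regular ring $S_L$, \cite[Thm.\ 23.1]{Mat}. Finally, $X_W$ defines a homomorphism $S_L\to W$, and $R=\widetilde R\otimes_{S_L}W$.
\end{proof}

\section{Combs with an inseparable handle}\label{sec:insep}
Here we construct combs in characteristic $p$ whose nodes can be smoothed infinitesimally, but not along any arc. We need a quantitative form of rigidity for the teeth.

\begin{mydef}
A morphism $\nu:\PP^1\to X$ is \emph{rigid of order $\ell$} if $\alpha\mapsto\nu\circ\alpha$ identifies $\PGL_2$ with a closed subscheme of an open subscheme of $\Hom(\PP^1,X)$, whose ideal $J$ satisfies $J^\ell=0$.
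\end{mydef}

For the whole section $\kappa=\overline{\mathbb{F}}_p$, and we fix the following data on a K3 surface $X$ over $\kappa$.
\begin{enumerate}
\item[(a)] An ordinary elliptic curve $E$ defined over $\mathbb{F}_p$, and an unramified morphism $g:E\to X$ such that $T_E\subseteq g^*T_X$ is not a direct summand.
\item[(b)] For $i=1,2$, a point $e_i\in E$ and a morphism $\nu_i:\PP^1\to X$, unramified at $0$, with $\nu_i(0)=g(e_i)$. The tangent lines of $\nu_i$ at $0$ and of $g$ at $e_i$ are distinct.
\item[(c)] An integer $\ell\geq1$ with $p>3\ell$, such that $\nu_1$ and $\nu_2$ are rigid of order $\ell$.
\end{enumerate}

\subsection{Choice of the attaching points}
Let $\Fr:E\to E$ be the Frobenius endomorphism and $V$ its dual. Then $V$ is \'etale, with kernel $G\simeq\mathbb{Z}/p\mathbb{Z}$. For a positive integer $N\equiv1\pmod p$, set
$$\varphi=[N]\circ\Fr,\qquad f_0=g\circ\varphi.$$
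Fix $\tilde e_i\in V^{-1}(e_i)$. Choose $\tilde q_i\in\varphi^{-1}(\tilde e_i)$, and put
$$q_i=V(\tilde q_i),\qquad d=\tilde q_1-\tilde q_2.$$
As $V$ commutes with $\varphi$, we have $\varphi(q_i)=e_i$. So if $d\notin G$, we obtain a comb with handle $f_0$ and teeth $\nu_1,\nu_2$. For given $N$ there are $N^2$ possible values of $d$.

\begin{lem}\label{frame}
The bundle $V^*f_0^*T_X$ has a basis $\tau,\rho$, pulled back under $\varphi$ from a basis of $V^*g^*T_X$, with the following properties.
\begin{enumerate}
\item The section $\tau$ comes from a nonzero invariant vector field on $E$.
\item A rational section $a\tau+b\rho$ descends to $f_0^*T_X$ if and only if
$$b(\xi+\gamma)=b(\xi),\qquad a(\xi+\gamma)=a(\xi)+\chi(\gamma)b(\xi)\qquad\text{for all }\gamma\in G,$$
where $\chi:G\to\kappa$ is an injective homomorphism. In particular $H^0(f_0^*T_X)=\kappa\tau$.
\item At $\tilde q_i$, the tangent line of the $i$-th tooth is spanned by $\lambda_i\tau+\rho$ for some $\lambda_i\in\kappa$.
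\end{enumerate}
Neither $\chi$ nor $\lambda_1,\lambda_2$ depend on $N$ or on the choice of the $\tilde q_i$.
\end{lem}
\begin{proof}
As $K_X$ is trivial, $g^*T_X$ is an extension of $\OO_E$ by $T_E\simeq\OO_E$. The map $V^*$ on $H^1(\OO_E)$ is the differential of the dual isogeny $\Fr$, and so is zero. Hence $V^*g^*T_X$ has a basis $\tau,\rho$, with $\tau$ generating $V^*T_E$ and $\rho$ lifting $1$. Translation by $\gamma\in G$ fixes $\tau$ and takes $\rho$ to $\rho-\chi_0(\gamma)\tau$, for a homomorphism $\chi_0:G\to\kappa$. By (a) the splitting does not descend, so $\chi_0$ is injective. By (b) the tangent line of $\nu_i$ at $\tilde e_i$ has a generator $\lambda_i\tau+\rho$.

Now pull back by $\varphi$. Since $N\equiv1\pmod p$, the map $\varphi$ acts on $G$ as the automorphism $\Fr$. The claims follow with $\chi=\chi_0\circ\Fr$.
\end{proof}

Let $\mathcal{S}$ be the space of rational sections of $f_0^*T_X$ which are regular away from $q_1,q_2$, and which have at worst a simple pole at $q_i$, with polar part tangent to the $i$-th tooth. If $\theta\in\mathcal{S}$ and $(x,y)$ are adapted coordinates at $\nu_i(0)$, then the function $\langle dy,\theta\rangle$ is regular at $q_i$.

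\begin{lem}\label{section}
There is a finite set $\Sigma\subseteq E$, containing $G$ and independent of $N$, such that the following holds whenever $d\notin\Sigma$. The space $\mathcal{S}$ has a basis $\tau,\theta_0$, where $\theta_0$ has a pole at both $q_1$ and $q_2$. For any adapted coordinates $(x,y)$ at $\nu_1(0)$, the function $\langle dy,\theta_0\rangle$ has nonzero derivative at $q_1$.
\end{lem}
\begin{proof}
We write down $\theta_0$ using the characteristic $p$ analogue of the Weierstrass zeta function, \cite{Vol}. A line bundle of degree one on $E$ has no $H^1$, so $f_0^*T_X$ has a rational section $Z\tau+\rho$ with at worst a simple pole at the origin and no other pole. Thus $Z$ has at worst simple poles along $G$, is regular elsewhere, and satisfies
$$Z(\xi+\gamma)=Z(\xi)+\chi(\gamma).$$
These conditions determine $Z$ from $\chi$ up to an additive constant. As $Z$ is non-constant, it has a pole at $0$. Choose the constant, an invariant derivation $'$ and a local parameter $w$ at $0$ such that $w'=1+O(w^2)$ and $Z=w^{-1}+O(w)$. Then $Y=\tfrac12(Z^2+Z')$ is regular at $0$, and
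$$Y(\xi+\gamma)=Y(\xi)+\chi(\gamma)Z(\xi)+\tfrac12\chi(\gamma)^2.$$

Put $Z_i(\xi)=Z(\xi-\tilde q_i)$, $Y_i(\xi)=Y(\xi-\tilde q_i)$ and $c=\lambda_1-\lambda_2$. Define
$$a=Y_1-Y_2+\lambda_1Z_1-\lambda_2Z_2,\qquad b=Z_1-Z_2+c.$$
By Lemma \ref{frame}, $\theta_0=a\tau+b\rho$ descends to $f_0^*T_X$. If $d\notin G$, it has simple poles at $\tilde q_1$ and $\tilde q_2$, with leading coefficients $\lambda_1\tau+\rho$ and $-(\lambda_2\tau+\rho)$. So $\theta_0\in\mathcal{S}$.

Given any $\theta\in\mathcal{S}$, subtract a multiple of $\theta_0$ to remove the pole at $q_1$. The coefficient of $\rho$ then descends to a function on $E$ with at most one simple pole, and so is constant. Hence there is no pole at $q_2$ either, and what remains is a multiple of $\tau$.

The functions $\langle dy,\tau\rangle$ and $\langle dy,\rho\rangle$ are pulled back under $\varphi$, so they are constant to order $p$ at $\tilde q_1$. At this point $\langle dy,\tau\rangle\neq0$ and $\langle dy,\lambda_1\tau+\rho\rangle=0$. Therefore, up to terms of order $p-1\geq2$, the function $\langle dy,\theta_0\rangle$ is a nonzero constant multiple of
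$$a-\lambda_1b=Y_1-Y_2+cZ_2-\lambda_1c.$$
The derivative of this function at $\tilde q_1$ is $\Theta(d)$, where
$$\Theta(\xi)=Y'(0)-Y'(\xi)+cZ'(\xi).$$
The rational function $\Theta$ does not depend on $N$. For $\gamma\in G$ we have
$$\Theta(\xi+\gamma)=Y'(0)-Y'(\xi)+(c-\chi(\gamma))Z'(\xi),$$
so $\Theta$ has a double pole at every $\gamma$ with $\chi(\gamma)\neq c$. Such $\gamma$ exist, as $\chi$ is injective. Thus $\Theta\neq0$, and we let $\Sigma$ be the union of $G$ and the zeroes of $\Theta$.
\end{proof}

\subsection{Smoothing the nodes}
Take any $N\equiv1\pmod p$ with $N^2>\#\Sigma$, and choose the $\tilde q_i$ so that $d\notin\Sigma$. Let $R_0$ be the complete local ring of the space of stable maps to $E\times X$ at the resulting comb. Let $\eps_1,\eps_2\in R_0$ define the loci where the two nodes persist.

\begin{prop}\label{isolated}
The elements $\eps_1,\eps_2$ are nilpotent, and $\dim R_0\leq1$.
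\end{prop}
\begin{proof}
Let $t_\eta$ denote translation by $\eta\in E$. The family $g\circ t_\eta\circ\varphi$ has derivative $\tau$ at $\eta=0$, and $\tau$ spans the tangent space of $\Hom(E,X)$ at $f_0$. So this family is the universal deformation of $f_0$. In particular, every deformation of $f_0$ has zero differential.

Consider a local homomorphism $R_0\to\kappa[[t]]$. Suppose for a contradiction that
$$e=\min(\ord\eps_1,\ord\eps_2)$$
is finite. Modulo $t^e$ both nodes persist, and the handle is $g\circ t_\eta\circ\varphi$ for some $\eta$. Lifting $\eta$, we obtain a morphism $f^\flat$ of the same form over $\kappa[[t]]/(t^{e+1})$. Over this ring and away from $q_1,q_2$, the morphisms $f$ and $f^\flat$ differ by a section $\theta$ of $f_0^*T_X$:
$$f^*P=(f^\flat)^*P+t^e\langle dP,\theta\rangle$$
for every local function $P$ on $X$. We expand this identity at $q_i$ in the parameter $u$ of Lemma \ref{normal}. The left side is $\eps_iP_{-1}u^{-1}+\sum_{n\geq0}P_nu^n$, while $(f^\flat)^*P$ is a power series in $u^p$. Hence
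\begin{equation}\label{small}
P_1,P_2\in(t^e),
\end{equation}
and
\begin{equation}\label{expansion}
\langle dP,\theta\rangle\equiv\frac{\eps_i}{t^e}P_{-1}\,u^{-1}+(\text{constant})+\frac{P_1}{t^e}\,u+\ldots\pmod t.
\end{equation}
Modulo $t$, the coefficient $P_{-1}$ is the derivative of $P$ along the tooth. So $\theta\in\mathcal{S}$, and $\theta$ has a pole at $q_i$ exactly when $\ord\eps_i=e$. This happens for at least one $i$. By Lemma \ref{section} we get $\theta=\mu\theta_0+\mu'\tau$ with $\mu\neq0$, and so $\ord\eps_1=e$.

We next apply the residue condition to the first tooth, over $A=\kappa[[t]]/(t^{2e+1})$. By (c), there is an ideal $I\supseteq(t^e)$ of $A$ with $I^\ell\subseteq(t^e)$, such that modulo $I$ the tooth is a reparametrisation of $\nu_1$. Then $I^{3\ell}=0$, and Lemma \ref{residue} applies with $m=3\ell<p$. In formula (\ref{resformula}) for $\Res f^*(\Pi\,dx)$, the terms with $n\geq2$ lie in $(t^{3e})=0$, by (\ref{small}). The term $\eps_1\Pi_{-1}x_1$ also vanishes, as $\Pi_{-1}\in(t)$ and $x_1\in(t^e)$. Since $x_{-1}$ is a unit, we are left with $\eps_1\Pi_1=0$ in $A$. Thus $\Pi_1\in(t^{e+1})$.

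By (\ref{expansion}), the function $\langle d\Pi,\theta\rangle$ has zero derivative at $q_1$. So does $\langle d\Pi,\tau\rangle$, being pulled back under $\varphi$, and therefore so does $\langle d\Pi,\theta_0\rangle$. But $(x,\Pi)$ are adapted coordinates, so this contradicts Lemma \ref{section}. We conclude that $\eps_1,\eps_2$ vanish along every arc, and hence are nilpotent.

Over $R_0/(\eps_1,\eps_2)$ the handle depends on the single parameter $\eta$. Along an arc on which $\eta$ also vanishes, the handle is $f_0$ and, by (c), the teeth are reparametrisations of the $\nu_i$. The attaching points lie in the zero-dimensional schemes $\{f_0^*y=0\}$, so they are constant as well. Such an arc is therefore constant. Thus $R_0/(\eps_1,\eps_2,\eta)$ is Artinian, and $\dim R_0\leq1$.
\end{proof}

\begin{prop}\label{nonzero}
The element $\eps_1\in R_0$ is not zero.
\end{prop}
\begin{proof}
We construct a deformation over $A=\kappa[t]/(t^{p+1})$ with $\eps_1\neq0$. Choose a local parameter $z$ at each $q_i$, and adapted coordinates $\mathbf{x}=(x,y)$ at each $\nu_i(0)$. Then
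$$f_0^*\mathbf{x}=\mathbf{F}_i(z)=\mathbf{a}_iz^p+\ldots$$
is a pair of power series in $z^p$. The $y$-component of $\mathbf{a}_i$ is nonzero, by (b) and because $\varphi$ has inseparable degree $p$. For $\theta=\theta_0+\mu'\tau$ we may write
$$\langle d\mathbf{x},\theta\rangle=(c_i/z,\,0)+\mathbf{S}_i(z)$$
at $q_i$, with $c_i\neq0$ and $\mathbf{S}_i$ regular. Since $\langle dy,\tau\rangle\neq0$ at $q_2$, we can choose $\mu'$ so that $\mathbf{S}_2(0)$ has zero $y$-component. Setting $r_2=0$ and choosing $r_1\in\kappa$ suitably, we then have
$$r_i^p\,\mathbf{a}_i+\mathbf{S}_i(0)=(b_i,0),\qquad i=1,2,$$
for some $b_i\in\kappa$.

Put $\delta_i=r_it$ and $\eps_i=c_it^p$. Let $\DD\to E_A$ be the curve given over a neighbourhood of $q_i$ by $uv_1=\eps_iv_0$, where $u=z-\delta_i$. Define $f:\DD\to X$ as follows.
\begin{itemize}
\item On $E\setminus\{q_1,q_2\}$, it is the deformation $f_0+t^p\theta$ of $f_0$.
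\item On the $i$-th punctured tooth, it is $v\mapsto\nu_i(v+b_it^p)$.
\item On the complete local ring at the $i$-th node, $f^*\mathbf{x}=\mathbf{F}_i(u+\delta_i)+t^p\mathbf{S}_i(u)+(v,0)$.
\end{itemize}
Substituting $v=\eps_i/u$ in the last expression gives $\mathbf{F}_i(z)+t^p\langle d\mathbf{x},\theta\rangle$, since $t^p\delta_i=0$. Substituting $u=\eps_i/v$ gives
$$\mathbf{a}_i\delta_i^p+t^p\mathbf{S}_i(0)+(v,0)=(v+b_it^p,\,0).$$
The three definitions therefore agree on the punctured branches, and glue to a deformation of the comb with $\eps_1=c_1t^p\neq0$.
\end{proof}

\section{Elliptic curves on K3 and Enriques surfaces}\label{sec:main}
It remains to produce the data (a)--(c) by reduction from characteristic zero, and to lift the combs of the previous section. Let $X$, $H$ and $E$ be as in Theorem \ref{main}.

\begin{lem}\label{data}
There are a smooth, proper family $\EE\to U$ of genus one curves over a smooth affine curve, an \'etale morphism $F:\EE\to X$, and an \'etale morphism $\psi$ from $E$ onto a fibre of $\EE$, such that $g=F\circ\psi$ has the following properties.
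\begin{enumerate}
\item The subbundle $T_E\subseteq g^*T_X$ is not a direct summand.
\item There are distinct rational curves $T_1,T_2\subseteq X$, with normalisations $\nu_i:\PP^1\to X$, and points $e_i\in E$, satisfying condition (b).
\item The morphisms $\nu_1,\nu_2$ are rigid of order $\ell$ for some $\ell$.
\end{enumerate}
Further, $T_1$ and $T_2$ may be any two distinct rational curves outside a certain finite set.
\end{lem}
\begin{proof}
Take the family of Theorem \ref{known}, with $U$ normalised. The morphism $F:\EE\to X$ is dominant, since otherwise all fibres would be birational to one curve. So $F^*\sigma\neq0$. The canonical bundle of $\EE$ is pulled back from $U$. After shrinking $U$, we may thus assume that $U$ is affine and that $F^*\sigma$ vanishes nowhere, so that $F$ is \'etale.

The open set $F(\EE)$ meets all but finitely many of the infinitely many rational curves on $X$. Let $T_1,T_2$ be two which it meets. The curve $F^{-1}(T_i)$ contains no fibre of $\EE$, as a genus one curve has no unramified map to $\PP^1$. Hence a general fibre meets $F^{-1}(T_i)$ transversally at a point lying over the smooth locus of $T_i$. A general fibre also has nonzero Kodaira--Spencer class. The fibres with both properties realise all but finitely many $j$-invariants, and the isogeny class of $E$ is infinite. So $E$ has an \'etale map $\psi$ onto one of them. This gives (2). It also gives (1), because $F^*T_X=T_\EE$ and $\psi^*$ is injective on $H^1(\OO)$.

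As $X$ is not uniruled, every deformation of $\nu_i$ over a connected reduced base has image $T_i$, and is birational onto it. So the free $\PGL_2$-orbit of $\nu_i$ is the reduction of a connected component of $\Hom(\PP^1,X)$. This gives (3).
\end{proof}

We pass to mixed characteristic by means of Cassels' embedding theorem, \cite{Cas}: if $K$ is a finitely generated extension of $\mathbb{Q}$ and $C\subseteq K^*$ is finite, then for infinitely many primes $p$ there is an embedding $K\hookrightarrow\mathbb{Q}_p$ taking $C$ into $\mathbb{Z}_p^*$.

\begin{lem}\label{reduction}
There are a finitely generated subring $\Lambda\subseteq k$, over which $X$, $H$, $E$ and the data of Lemma \ref{data} are defined, and an embedding $\Lambda\hookrightarrow\mathbb{Z}_p$, with the following properties. The schemes $X$, $E$ and $\EE\to U$ are smooth and proper, and $F$ and $\psi$ are \'etale. Over $\kappa=\overline{\mathbb{F}}_p$, conditions (a)--(c) hold, and $\nu_1,\nu_2$ are birational onto distinct curves. Finally, $p\nmid(H\cdot(T_1+T_2))$.
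\end{lem}
\begin{proof}
Spread out all the data, including the points of $E[3]$ and the subschemes of $\Hom(\PP^1,X)$ which witness rigidity of order $\ell$. After enlarging $\Lambda$, the smoothness and \'etaleness conditions hold, and all assertions of Lemma \ref{data} concerning $g$, $\nu_i$ and $e_i$ hold on each geometric fibre, with the same $\ell$. Invert also $(3\ell)!$ and $(H\cdot(T_1+T_2))$. Cassels' theorem, applied to a set of generators, embeds $\Lambda$ in some $\mathbb{Z}_p$. Necessarily $p>3\ell$ and $p\nmid(H\cdot(T_1+T_2))$.

It remains to see that $E$ is ordinary modulo $p$. Its $3$-torsion is rational over $\mathbb{F}_p$, so $3$ divides both $p-1$ and $\#E(\mathbb{F}_p)$. A supersingular curve over $\mathbb{F}_p$, $p\geq5$, has $p+1$ points, which excludes this.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Base change along $\Lambda\hookrightarrow\mathbb{Z}_p\subseteq W=W(\kappa)$. For large $N\equiv1\pmod p$, consider the comb of Section \ref{sec:insep} on the special fibre. Let $R$ be its deformation ring over $W$, and let $\eps_1,\eps_2\in R$ define the loci where the nodes persist. The image cycle of the comb is
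$$pN^2\,g_*[E]+T_1+T_2.$$
Its class extends to $X_W$, and its degree with respect to $H$ is prime to $p$. By Propositions \ref{isolated} and \ref{flat}, the ring $R$ is flat over $W$. By Proposition \ref{nonzero}, it follows that
\begin{equation}\label{key}
\eps_1\neq0\quad\text{in }R[1/p].
\end{equation}

Each maximal ideal $\mathfrak{n}$ of $R[1/p]$ comes from a local homomorphism $R\to O$, where $O$ is the ring of integers of a finite extension of $W[1/p]$. We claim that some $\mathfrak{n}$ does not contain both $\eps_1$ and $\eps_2$.

Suppose that $\eps_1,\eps_2\in\mathfrak{n}$. We then have a family of combs over $O$, and we first check that its generic member is transverse. Since $F$ is \'etale, the handle lifts to $\EE$ over every Artinian quotient of $O$, as it does over $\kappa$. Its composite with the projection to the affine curve $U$ is constant. By Grothendieck's existence theorem, the handle factors through a morphism from $E_O$ to the fibre of $\EE$ over an $O$-point of $U$. This morphism is non-constant, and so is \'etale in characteristic zero. Formally near its node, each tooth also lifts to $\EE$, and it is \'etale over $U$ because this holds over $\kappa$. So the generic comb is transverse at both nodes. Corollary \ref{transverse}, applied after extension to an algebraic closure of the residue field of $\mathfrak{n}$, shows that $\eps_1=0$ in $R[1/p]/\mathfrak{n}^r$ for all $r$. If this held for every $\mathfrak{n}$, it would contradict (\ref{key}). The claim follows.

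We thus have a family of stable maps over some $O$ in which at least one node is smoothed. The generic fibre has degree one over $E$, and so has a component isomorphic to $E$. The closure of this component meets the special fibre in the handle and in those teeth for which $\eps_i\neq0$. Let $f:E\to X$ be the map on this component, defined over $O[1/p]$. Then $f_*[E]$ specialises to
\begin{equation}\label{cycle}
pN^2\,g_*[E]+\sum_{\eps_i\neq0}T_i.
\end{equation}
Over $\kappa$ the curves $T_1$ and $T_2$ are distinct, and neither is the image of the unramified map $g$. So (\ref{cycle}) has a component of multiplicity one. The cycle $f_*[E]$ is divisible by the degree of $f$ onto its image, and hence so is its specialisation. Therefore $f$ is birational onto its image. Moreover $\deg f^*H\geq pN^2$.

Let $K\subseteq k$ be the fraction field of $\Lambda$. The morphisms $E\to X$ of this degree which are birational onto their image form a constructible subset of a $K$-scheme of finite type. We have shown that this subset is nonempty, so it has a $k$-point. As $N$ may be taken arbitrarily large, the theorem follows.
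\end{proof}

\begin{proof}[Proof of Corollary \ref{enriques}]
We may assume that $Y$ is minimal. The K3 case is Theorem \ref{main}.

Let $Y$ be an Enriques surface, with K3 cover $\pi:X\to Y$ and involution $\iota$. No rational curve is invariant under $\iota$, as every automorphism of $\PP^1$ has a fixed point. So each rational curve on $X$ maps birationally to its image in $Y$. In Lemma \ref{data}, choose $T_2\neq\iota(T_1)$. Enlarge $\Lambda$ so that $\pi$ is defined and \'etale over $\Lambda$, and so that $\pi\circ\nu_1$ and $\pi\circ\nu_2$ are birational onto distinct curves in every fibre. Then the pushforward of (\ref{cycle}) under $\pi$ still has a component of multiplicity one. Hence $\pi\circ f$ is birational onto its image, and we descend to $k$ as before.

In the remaining cases $Y$ has a finite \'etale cover by an abelian surface. An elliptic curve lying on $Y$ is then isogenous to a factor of this abelian surface, and there are at most two such isogeny classes.
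\end{proof}

\begin{remark}
The proof does not determine the singularities of the curves $f(E)$. In particular, we do not claim that they are nodal.
\end{remark}

\end{document}
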